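\documentclass[11pt]{article}
\usepackage{times,fullpage,amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{hyp}{Hypothesis}
\newenvironment{reminder}[1]{\par\smallskip\noindent{\bf Reminder of #1. }\em}{\par\smallskip}
\newcommand{\eps}{\varepsilon}
\newcommand{\Ot}{\widetilde{O}}
\newcommand{\ecc}{\mathrm{ecc}}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\IN}{\mathrm{in}}
\newcommand{\OUT}{\mathrm{out}}

\title{Approximating the diameter in less than $m\sqrt n$ time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Roditty and Vassilevska Williams showed how to compute, in $\Ot(m\sqrt n)$ expected time, an estimate $\hat D$ of the diameter $D$ of an unweighted $n$-vertex, $m$-edge graph with $(2D-1)/3\le \hat D\le D$. We give faster algorithms with the same approximation factor. For undirected unweighted graphs we obtain running time $O(n^{1+\eps}\sqrt m+n^{1.84+\eps})$, for every constant $\eps>0$, at the price of an extra additive error of $4$. For $m=n^{3/2}$ this lowers the best known exponent from more than $1.999$ to $1.84+\eps$.

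For directed graphs with $m\ge n^{3/2}$ we obtain the original guarantee deterministically in $\Ot(nm^{2/3})$ time. We show that $\min\{m\sqrt n,nm^{2/3}\}$ is then optimal for combinatorial algorithms at every density, under a $\forall\exists$ variant of the combinatorial $k$-clique hypothesis. For arbitrary nonnegative weights we give a $3/2$-approximation with no additive error in $\Ot(n^{3/2}\sqrt m)$ time. Under the same hypothesis, no combinatorial algorithm is polynomially faster on dense graphs.
\end{abstract}

\section{Introduction}

The diameter $D$ of a graph is the largest distance between two of its vertices. A shortest paths computation from every vertex finds it in $\Ot(mn)$ time. Building on the work of Aingworth, Chekuri, Indyk and Motwani~\cite{ACIM}, Roditty and Vassilevska Williams~\cite{RV} showed that $\Ot(\sqrt n)$ such computations suffice for an \emph{almost $3/2$-approximation}, that is, a $3/2$-approximation up to a small additive error. In unweighted graphs their algorithm runs in $\Ot(m\sqrt n)$ expected time and returns an integer $\hat D$ with $(2D-1)/3\le\hat D\le D$. With nonnegative weights of at most $W$ the lower bound becomes $(2D-W)/3$; see~\cite{KRQV}, where the algorithm is also derandomized.

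For $m=\Ot(n)$ this result is conditionally optimal both in its approximation factor~\cite{RV} and in its running time~\cite{BRSVW,Li}. (These lower bounds were stated under the strong exponential time hypothesis, whose refutation was recently announced; see~\cite{Gaspers}. The reductions also apply to orthogonal vectors problems.) For denser graphs the picture is much less complete.

In undirected unweighted graphs, Backurs, Roditty, Segal, Vassilevska Williams and Wein~\cite{BRSVW} obtained an almost $3/2$-approximation in $\Ot(n^2)$ time. At $m=n^{3/2}$ both this bound and $m\sqrt n$ are quadratic. Kirkpatrick, Roditty, Qi and Vassilevska Williams~\cite{KRQV} reached $\Ot(nm^{3/5})$ time by relaxing the factor to $5/3$. Very recently, new matrix multiplication data structures gave an almost $3/2$-approximation in $O(n^{2-0.0000133\gamma})$ time when $m\le n^{2-\gamma}$~\cite{MMDS}. Our main result replaces the saving $0.0000133\gamma$ by essentially $\min\{\gamma/2,\,0.16\}$.

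\begin{theorem}\label{T-undirected}
For every constant $\eps>0$ there is a randomized algorithm for connected undirected unweighted graphs that, with high probability, runs in $O(n^{1+\eps}\sqrt m+n^{1.84+\eps})$ time and returns $\hat D$ with $(2D-1)/3-4\le\hat D\le D$.
\end{theorem}

Among almost $3/2$-approximations, this is a polynomial improvement for $m=n^\theta$ with any $1.34<\theta<2$. For $\theta>1.4$ it is also faster than the $5/3$-approximation of~\cite{KRQV}. The additive error does not depend on $\eps$, but it is larger than those of~\cite{RV,BRSVW}.

The algorithm of~\cite{RV} spends its time on $\Ot(\sqrt n)$ breadth-first searches. We simulate these searches with additive error $4$. Consider a shortest path and the vertices within distance $2$ of it. If there are many of them, then a small random set contains one, and a few searches from that set handle the path. If there are few, then the edges of the path lie in narrow blocks of the adjacency matrix, and many searches can cross a block together by one matrix product. A path of this second kind meets only a few of the wider blocks, so these can be multiplied less often.

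Two of the ingredients come from earlier work. Sampling near a shortest path goes back to~\cite{ACIM,DHZ}, and Woodruff~\cite{Woodruff} chose the sampling rate according to the neighborhood of the whole path. Jin, Kirkpatrick, Stawarz and Vassilevska Williams~\cite{JKSV} used clusters of constant diameter to turn distance products into ordinary matrix products. What we add is the use of a single quantity, the size of the radius-$2$ ball, to control the sampling rate, the width of the blocks and how often each block is processed.

We next turn to directed graphs, where we keep the guarantee of~\cite{RV} exactly.

\begin{theorem}\label{T-directed}
Let $G$ be a directed or undirected graph with $m\ge n^{3/2}$ edges and weights in $[0,W]$. An estimate with $(2D-W)/3\le\hat D\le D$ can be computed deterministically in $\Ot(nm^{2/3})$ time.
\end{theorem}

Chechik, Larkin, Roditty, Schoenebeck, Tarjan and Vassilevska Williams~\cite{CLRSTV} removed the additive error in $\Ot(\min\{m^{3/2},mn^{2/3}\})$ time. We improve this for $m>n^{5/3}$.

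\begin{theorem}\label{T-true}
Let $G$ be a directed or undirected graph with nonnegative weights. An estimate with $2D/3\le\hat D\le D$ can be computed deterministically in $\Ot(n^{3/2}\sqrt m)$ time.
\end{theorem}

On dense graphs the two exponents drop from $5/2$ to $7/3$ and from $8/3$ to $5/2$. Both algorithms are short modifications of tests on pairs of balls from~\cite{RV,CLRSTV,BRSVW,KRQV}. Both are combinatorial, in the usual informal sense that they avoid fast matrix multiplication. (With matrix multiplication and polynomially bounded integer weights, Zwick's $\Ot(n^\omega)$ time approximation scheme~\cite{Zwick} is also available.)

Our last result gives evidence that these are the right combinatorial exponents. It is a reduction from \emph{clique extension}, a problem on $k$-partite graphs with parts of size $N$ that exhaustive search solves in $O(N^k)$ time. We define it in Section~\ref{s-hard}.

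\begin{theorem}\label{T-hard}
Fix a rational $\theta\in(1,2]$ and $0<\eps<1/2$. Suppose that the diameter of directed graphs with at most $n$ vertices and at most $m=n^\theta$ edges can be $(5/3-\eps)$-approximated, even with a constant additive error,
\begin{enumerate}
\item[(a)] in $O(\min\{m\sqrt n,\,nm^{2/3}\}\cdot n^{-\eps})$ time for unweighted graphs, or
\item[(b)] in $O(mn^{1/2-\eps})$ time for weighted graphs.
\end{enumerate}
Then for some $j<k$ with $k\ge3$, one call to this algorithm solves $(j,k)$-clique extension in $O(N^{k-\eps})$ time.
\end{theorem}

The ideal result for undirected unweighted graphs would be an almost $3/2$-approximation in $\Ot(m+n^{3/2})$ time. We neither obtain this nor rule it out, and for $m\le n^{1.34}$ we do not improve on~\cite{RV}. For weighted graphs without additive error, a gap remains between the upper bounds and Theorem~\ref{T-hard}(b) when $1<\theta<2$.

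\paragraph{Notation.}
Let $G=(V,E)$ be a simple graph. We assume that it is (strongly) connected, which can be tested in linear time. We write $d(u,v)$ for the distance from $u$ to $v$, and $\ecc(u)=\max_v d(u,v)$. For $S\subseteq V$, let $d(v,S)=\min_{x\in S}d(v,x)$ and $d(S,v)=\min_{x\in S}d(x,v)$. The notation $\Ot$ hides polylogarithmic factors. An event holds with high probability (whp) if it fails with probability at most $n^{-c}$, for a constant $c$ of our choice.

\section{Diameter approximation and clique extension}\label{s-hard}

Fix integers $1\le j<k$ and consider a $k$-partite graph with parts of size $N$. We call the first $j$ parts \emph{universal} and the others \emph{existential}. A set of vertices from distinct parts is \emph{consistent} if each of its existential vertices is adjacent to all its other vertices. A tuple with one vertex from each universal part is \emph{extendable} if it is contained in a consistent set of $k$ vertices. The \emph{$(j,k)$-clique extension} problem asks whether all such tuples are extendable.

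\begin{hyp}\label{H}
For all $1\le j<k$ with $k\geq 3$ and all $\eps>0$, no combinatorial algorithm solves $(j,k)$-clique extension in $O(N^{k-\eps})$ time.
\end{hyp}

The case $(2,3)$ asks whether a Boolean matrix product has only ones. This is essentially the problem of recognizing diameter $2$, whose complexity was raised in~\cite{Chung,ACIM}. The case $(j,j+1)$ is the partite $j$-dominating set problem in the complement graph. The hypothesis changes quantifiers in the combinatorial $k$-clique hypothesis, much as the All-Nodes $k$-Cycle hypothesis of~\cite{ADLV} does for cycles. We do not know how to derive it from a standard hypothesis. Theorem~\ref{T-hard} itself is an unconditional reduction, and our algorithms do not depend on Hypothesis~\ref{H}.

We first show how to combine three reachability problems into one diameter instance, following the pattern of the $3$ versus $5$ constructions in~\cite{BRSVW,Li}. A \emph{system} consists of sets $A,B,P,Q$, labelings $\alpha:A\to P$ and $\beta:B\to Q$, and three disjoint DAGs of constant depth:
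\begin{itemize}
\item $F_0$, with sources $A$ and sinks $B$;
\item $F_1$, with a source $a'$ for each $a\in A$, and with sinks $Q$;
\item $F_2$, with sources $P$, and with a sink $b'$ for each $b\in B$.
\end{itemize}
The vertices of $F_0$ are split into a \emph{front}, containing $A$, and a \emph{back}, containing $B$. No edge goes from the back to the front. Edges from the front to the back are called \emph{long}. We require that $\alpha$ extends to the front and $\beta$ to the back so that every edge that is not long joins equal labels.

The system is \emph{complete} if in each of the three DAGs every designated source reaches every designated sink. A pair $(a,b)\in A\times B$ is \emph{blocked} if $a$ does not reach $b$ in $F_0$, $a'$ does not reach $\beta(b)$ in $F_1$, and $\alpha(a)$ does not reach $b'$ in $F_2$.

\begin{lemma}\label{L-system}
Fix an integer $M\ge2$. From a system with $O(n)$ vertices and $O(m)$ edges, where $m\ge n$, one can build in $O(m)$ time a directed graph with $O(n)$ vertices, $O(m)$ edges and weights in $\{1,M\}$. Its diameter is at most $3M+O(1)$ if the system is complete, where the $O(1)$ term is independent of $M$, and at least $5M$ if some pair is blocked. If there are $O(n)$ long edges, the graph can be made unweighted.
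\end{lemma}
\begin{proof}
Start with $F_0\cup F_1\cup F_2$. Give each long edge weight $M$, or in the unweighted case subdivide it into $M$ edges. Add the following paths, each with $M$ edges and new inner vertices:
\[
a^\circ\leadsto a,\ \ a\leadsto a'\ \ (a\in A);\qquad b'\leadsto b,\ \ b\leadsto b^\circ\ \ (b\in B);\qquad p^\circ\leadsto p\ \ (p\in P);\qquad q\leadsto q^\circ\ \ (q\in Q).
\]
Here $a^\circ,b^\circ,p^\circ,q^\circ$ are new vertices. Also add a new \emph{central} path $c\leadsto c'$ with $M$ edges.

We partition the vertices in two ways. Let $X_0$ consist of the paths $a^\circ\leadsto a$ without their last vertices. Let $X_1$ consist of the front, the inner vertices of the long edges, and the paths $a\leadsto a'$ and $p^\circ\leadsto p$ without their last vertices. Every vertex of $X_1$ inherits a label in $P$. Let $X_2$ contain the remaining vertices.

Symmetrically, let $Y_0$ consist of the paths $b\leadsto b^\circ$ without their first vertices. Let $Y_1$ consist of the back, the inner vertices of the long edges, and the paths $b'\leadsto b$ and $q\leadsto q^\circ$ without their first vertices. Every vertex of $Y_1$ inherits a label in $Q$. Let $Y_2$ contain the remaining vertices.

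Finally, add an edge from each vertex of $X_1$ with label $p$ to $p^\circ$, and from $q^\circ$ to each vertex of $Y_1$ with label $q$. Add edges from all of $X_2$ to $c$ and from $c'$ to all of $Y_2$. We omit loops and duplicate edges. The size bounds are immediate.

Suppose that the system is complete, and let $x\in X_i$ and $y\in Y_{i'}$. The vertex $x$ reaches $X_2$ within distance $(2-i)M+1$, and $y$ is reached from $Y_2$ within distance $(2-i')M+1$. So if $i+i'\ge2$, the central path gives $d(x,y)\le3M+O(1)$. For $(i,i')=(0,0),(0,1),(1,0)$ we get the same bound by crossing $F_0,F_1,F_2$, respectively.

Now suppose that $(a,b)$ is blocked, and consider a path $\pi$ from $a^\circ$ to $b^\circ$. Before it first reaches $X_2$, it traverses $a^\circ\leadsto a$ and then a whole long edge, the whole path $a\leadsto a'$, or a whole path $p^\circ\leadsto p$. Hence $d(a^\circ,X_2)\ge2M$, and symmetrically $d(Y_2,b^\circ)\ge2M$. The central path can be entered only at $c$ and left only at $c'$. So if $\pi$ uses it, then $\pi$ has length at least $5M$.

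Assume that $\pi$ avoids the central path. It spends $2M$ on $a^\circ\leadsto a$ and $b\leadsto b^\circ$. Each crossing of $F_1$ or $F_2$ costs another $2M$, on the paths that lead into and out of that DAG. It therefore suffices to rule out paths with at most one crossing.

With no crossing, $\pi$ goes from $a$ to $b$ in $F_0$, which is impossible. Suppose that its only crossing is of $F_1$. No other vertex of $A$ is reachable from $a$ without the central path, so $\pi$ enters $F_1$ at $a'$. It leaves at some $q\in Q$. After that it cannot visit any $p^\circ$, since $p^\circ$ leads only to $F_2$. So it stays among vertices of $Y_1$ with label $q$ until it arrives at $b$. Thus $q=\beta(b)$, which is impossible. A single crossing of $F_2$ is symmetric.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T-hard}]
From an instance of clique extension we build a system that is complete if all tuples are extendable, and that has a blocked pair otherwise.

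We divide the parts into groups. A letter such as $u$ names a group, and also ranges over the tuples with one vertex from each part of that group. An expression such as $(u,t)\to(u,z)\to(u,v)$ denotes a layered DAG. Each layer contains all tuples on the indicated groups. Two tuples in consecutive layers are joined if they agree on their common parts and their union is consistent. We write $\Rightarrow$ for long edges. The integer $g$ is chosen so that all group sizes below are positive integers.

\medskip\noindent{\bf Case 1:} [unweighted, $\theta\le3/2$].
Take universal groups $u,v,t$ of $g$ parts each, and an existential group $z$ of $e=2g(\theta-1)$ parts. Put $n=N^{2g}$ and $m=N^{2g+e}$, so that $N^k=m\sqrt n$. Let $A=\{(u,t)\}$ and $B=\{(v,t)\}$, with labels $u$ and $v$, and let
\[
F_0:\ (u,t)\to(u,z)\to(u,v)\Rightarrow v\to(v,t),\qquad
F_1:\ (u,t)\to z\to v,\qquad F_2:\ u\to z\to(v,t).
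\]
As $e\le g$, there are $O(n)$ vertices, $O(n)$ long edges and $O(m)$ edges. For any $t'$, each of the following holds exactly when $(u,v,t)$ is extendable: $(u,t)$ reaches $(v,t')$ in $F_0$; $(u,t)$ reaches $v$ in $F_1$; $u$ reaches $(v,t)$ in $F_2$. This gives both required properties.

\medskip\noindent{\bf Case 2:} [weighted].
Keep the groups, $F_1$ and $F_2$ of Case 1, where now $e\le2g$. Split $z$ into equal groups $z_1,z_2$, and let
\[
F_0:\ (u,t)\to(u,z_1)\Rightarrow(v,z_2)\to(v,t).
\]
Then $(u,t)$ reaches $(v,t)$ exactly when $(u,v,t)$ is extendable. To connect the other pairs, add front vertices $[u,y]$ and back vertices $[v,y]$, where $y$ is a single vertex from a part of group $t$. Add the edges $(u,t)\to[u,y]$ for $y\in t$, all edges $[u,y]\Rightarrow[v,y]$, and the edges $[v,y]\to(v,t')$ for $y\notin t'$. These connect $(u,t)$ to $(v,t')$ exactly when $t\ne t'$. There are again $O(n)$ vertices and $O(m)$ edges.

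\medskip\noindent{\bf Case 3:} [unweighted, $\theta>3/2$].
Let $f=g(3/\theta-1)$, so that $g/2\le f\le g$. Take universal groups $u$ and $t$ of $f$ and $g$ parts, and existential groups $z_1,z_2$ of $g$ parts each. Put $n=N^{f+g}$ and $m=N^{3g}$, so that $N^k=nm^{2/3}$. Let $A$ and $B$ be copies of $\{(u,t)\}$, both labeled by $u$. Since $2(f+g)\ge3g$, we can cover the parts of $t,z_1,z_2$ by two sets $I,J$, each consisting of $f+g$ of these parts, with $t\subseteq I$. Let
\[
F_0:\ (u,t)\to(u,z_1)\to(u,z_2)\to(u,t)\Rightarrow(u,t),\qquad F_1:\ (u,t)\to I\to J\to u.
\]
The source $(u,t)$ reaches the sink $(u,t)$ in $F_0$ exactly when $(u,t)$ is extendable. The same holds for reaching the sink $u$ in $F_1$.

We connect all other pairs directly. In $F_0$, join the source $(u,t)$ to $(u,t')$ in the fourth layer for every $t'\ne t$. For $u'\ne u$ and all $t,t'$, add the route $(u,t)\to[u,u']\Rightarrow[u']\to(u',t')$ to the sink $(u',t')$, where the bracketed vertices are new. In $F_1$, join $(u,t)$ to every sink $u'\ne u$. These additions preserve the two equivalences above. Let $F_2$ be the reverse of $F_1$. As $f\le g$, there are $O(n)$ vertices, $O(n)$ long edges and $O(m)$ edges.

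\medskip
In every case the system is built in $O(m)\le O(N^{k-1})$ time. Apply Lemma~\ref{L-system} with a sufficiently large constant $M$. The approximation algorithm separates diameter $3M+O(1)$ from diameter $5M$, in $O(N^kn^{-\eps})\le O(N^{k-\eps})$ time.
\end{proof}

\section{The algorithm of Roditty and Vassilevska Williams}\label{s-RV}

The algorithm of~\cite{RV} first chooses a small set of vertices and then searches from each of them. The first step already takes nearly linear time. We recall it for undirected graphs, with its proof.

\begin{lemma}[\cite{RV}]\label{L-RV}
In an undirected unweighted graph one can find in $\Ot(m)$ time a set $S$ of $\Ot(\sqrt n)$ vertices such that whp $\max_{x\in S}\ecc(x)\ge(2D-1)/3$.
\end{lemma}
\begin{proof}
Let $\Gamma(v)$ be the $\lceil\sqrt n\rceil$ vertices closest to $v$, with ties broken in a fixed order. A random set $S_0$ of size $\Theta(\sqrt n\log n)$ meets every $\Gamma(v)$ whp. One BFS finds a vertex $w$ maximizing $r=d(w,S_0)$, and another finds $\Gamma(w)$. Let $S=S_0\cup\Gamma(w)$ and $\rho=\max_{x\in S}\ecc(x)$.

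Let $d(a,b)=D$. Some vertex of $S_0$ is within distance $r$ of $a$, so $D\le\rho+r$. We may assume that $r\ge1$ and $b\notin S$, since otherwise $\rho=D$. The set $\Gamma(w)$ meets $S_0$, so it contains every vertex within distance $r-1$ of $w$. In particular it contains the vertex $y$ at distance $r-1$ from $w$ on a shortest path to $b$. Then $D\le d(a,y)+d(y,b)\le\rho+(\rho-r+1)$. Adding the two inequalities gives $2D\le3\rho+1$.
\end{proof}

\section{Improving the running time for undirected graphs}\label{s-undirected}

In this section $G$ is undirected and unweighted, and $\eps>0$ is a small constant. (A summary of the algorithm is in the appendix.) We use $n$ only as an upper bound on the number of vertices, so we may round it up to a sufficiently large power of $4$. The algorithm has one parameter $L\le n^{0.16}$, which is a power of $2$. A \emph{scale} is a power of two $K$ with $L\le K\le\sqrt n$. Our aim is running time $\Ot(mL+n^{2+\eps}/L)$.

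\subsection{Relaxing many edges at once}

Let $\omega(a,b,c)$ be the exponent of multiplying an $n^a\times n^b$ matrix by an $n^b\times n^c$ matrix. This function is symmetric, homogeneous and convex~\cite{LR}. We use the following bounds of Le Gall and Urrutia~\cite{LGU}:
\begin{equation}\label{E-mm}
\omega(1,0.31,1)=2,\qquad\omega(1,0.529,1)\le2.058,\qquad\omega(1,2,1)<3.26.
\end{equation}
The next lemma says that on the products we need, fast matrix multiplication saves a factor of $L$ over the naive method.

\begin{lemma}\label{L-mm}
Let $K$ be a scale, let $\sigma\ge n/(KL)$ be a power of two, and let $\tau=\sigma/L$. A Boolean matrix product with dimensions $K,\tau,\sigma$, in any order, takes $O(n^\eps K\tau\sigma/L)$ time.
\end{lemma}
\begin{proof}
By cutting the matrices into pieces we may assume that $\sigma=n/(KL)$. Let $\xi(a,b,c)=a+b+c-\omega(a,b,c)$. This function is symmetric, homogeneous and concave. Cutting into pieces also shows that it is nondecreasing in each argument. Write $L=n^\delta$ and $K=n^\kappa$, where $\delta\le0.16$ and $\delta\le\kappa\le1/2$. We must show that
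\[
\xi(\kappa,\ 1-\kappa-2\delta,\ 1-\kappa-\delta)\ge\delta .
\]
By concavity it suffices to check the two extreme values of $\kappa$.

If $\kappa=\delta$, the last two arguments are at least $0.52\ge\delta/0.31$. The left side is then at least $\xi(\delta,\delta/0.31,\delta/0.31)=\delta$.

If $\kappa=1/2$, put $y=\delta/0.471$. Then $y\le0.34\le1/2-\delta$ and $0.529y=y-\delta\le1/2-2\delta$. The left side is at least $\xi(y,0.529y,y)\ge0.471y=\delta$.

Rounding the three exponents up to multiples of $\eps/10$ shows that finitely many multiplication algorithms cover all values of $\delta$ and $\kappa$.
\end{proof}

Let $B(v)$ be the set of vertices within distance $2$ of $v$. Cohen's size estimation method~\cite{Cohen} approximates all the sizes $|B(v)|$ within any constant factor larger than $1$, whp, in $\Ot(m)$ time. (It repeats the following $O(\log n)$ times: give the vertices random ranks, and find the least rank in every $B(v)$ by two passes over the edges.) We may therefore assume that we know powers of two $b(v)$ with
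\[
|B(v)|\le b(v)\le4|B(v)|.
\]
Let $G_\sigma$ be the subgraph induced by the vertices with $b(v)\le\sigma$.

\begin{lemma}\label{L-blocks}
For positive integers $\tau\le\sigma$, the edges of $G_\sigma$ can be partitioned in $O(m)$ time into at most $n\tau$ \emph{light} edges and at most $n/\tau$ \emph{blocks}. Each block comes with vertex sets $R$ and $C$, where $|R|=\tau$ and $|C|\le\sigma$. Each edge of the block joins $R$ to $C$, and any two vertices of $R\cup C$ are within distance $4$ in $G$.
\end{lemma}
\begin{proof}
Start with $G_\sigma$, and repeat the following while some vertex $c$ has at least $\tau$ remaining neighbors. Let $R$ be $\tau$ of them, and let $C$ be the set of all remaining neighbors of vertices of $R$. Make a block from the remaining edges that touch $R$, and delete $R$. We have $R\cup C\subseteq B(c)$, and $|B(c)|\le\sigma$ because $c$ belongs to $G_\sigma$. Each step deletes $\tau$ vertices. At the end all degrees are below $\tau$, and we declare the remaining edges light. Degrees only decrease, so one pass over the vertices $c$ suffices.
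\end{proof}

For a set $X$ of sources we will maintain labels $\ell(x,v)\in\mathbb Z\cup\{\infty\}$, for $x\in X$ and $v\in V$. They are \emph{valid} if $\ell(x,v)\ge d(x,v)$ for all $x$ and $v$. To \emph{relax} a set of edges is to lower some labels, keeping them valid, so that
\[
\ell_{\rm new}(x,v)\le\ell_{\rm old}(x,u)+1
\]
for every source $x$ and both orientations $(u,v)$ of every edge in the set.

\begin{lemma}\label{L-relax}
Let $K,\sigma,\tau$ be as in Lemma~\ref{L-mm}, and let $|X|=\Ot(K)$. Given valid labels and the partition of Lemma~\ref{L-blocks}, all edges of $G_\sigma$ can be relaxed in $\Ot(n^{1+\eps}K\sigma/L)$ time.
\end{lemma}
\begin{proof}
We relax the light edges one by one, in $O(|X|n\tau)=\Ot(nK\sigma/L)$ time. Labels only decrease, so we may then treat the blocks one after another.

Consider a block, and let $\lambda_x=\min_{v\in R\cup C}\ell(x,v)$. We ignore the sources with $\lambda_x=\infty$. For $i=0,1,2$, form the Boolean $X\times R$ matrix that marks the pairs with $\ell(x,u)=\lambda_x+i$. Multiply it by the $R\times C$ adjacency matrix of the block. A one in position $(x,v)$ certifies that $d(x,v)\le\lambda_x+i+1$. Compute the three analogous products with $R$ and $C$ exchanged, and then lower the labels to the certified values wherever these are smaller.

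Finally, lower every $\ell(x,v)$ with $v\in R\cup C$ to at most $\lambda_x+4$. This is valid by Lemma~\ref{L-blocks}, and it handles the edges $(u,v)$ with $\ell_{\rm old}(x,u)\ge\lambda_x+3$.

The work on a block is dominated by the six products. By Lemma~\ref{L-mm}, all blocks together take $(n/\tau)\cdot\Ot(n^\eps K\tau\sigma/L)$ time.
\end{proof}

\subsection{Graphs of small diameter}

Throughout this subsection we assume that $D\le2L$. The \emph{volume} of a path $\pi$ is $\vol(\pi)=\sum_{v\in\pi}b(v)$. We first show that $K$ sources can follow all shortest paths of volume at most $n/K$, within a time bound that does not depend on $K$.

\begin{lemma}\label{L-search}
Let $K$ be a scale, let $|X|=\Ot(K)$, and let $\ell_0$ be valid labels. In $\Ot(m+n^{2+\eps}/L)$ time one can compute valid labels $\ell$ such that
\[
\ell(x,v)\le\ell_0(x,y)+d(y,v)
\]
whenever $x\in X$ and some shortest path from $y$ to $v$ has volume at most $n/K$.
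\end{lemma}
\begin{proof}
For $i=0,\dots,\log_2L$, let $\sigma_i=2^in/(KL)$. Partition $G_{\sigma_i}$ by Lemma~\ref{L-blocks} with $\tau=\sigma_i/L$. This is a positive integer because $KL^2\le n$. Starting from $\ell_0$, run rounds $t=1,\dots,4L$. In round $t$, relax $G_{\sigma_i}$ for every $i$ such that $2^i$ divides $t$.

The graph $G_{\sigma_i}$ is relaxed $4L/2^i=4n/(K\sigma_i)$ times. By Lemma~\ref{L-relax}, these relaxations take $\Ot(n^{2+\eps}/L)$ time in total. There are $O(\log n)$ values of $i$, which gives the time bound.

Let $y=v_0,\dots,v_p=v$ be a shortest path of volume at most $n/K$. Note that $p\le2L$. Let $i_j$ be the least index $i$ for which $G_{\sigma_i}$ contains the edge $v_{j-1}v_j$. It exists because the largest $\sigma_i$ is $n/K$. Since the values $b(\cdot)$ are powers of two,
\[
2^{i_j}\le1+\frac{b(v_{j-1})+b(v_j)}{\sigma_0}.
\]
Once $\ell(x,v_{j-1})\le\ell_0(x,y)+j-1$ holds, at most $2^{i_j}$ further rounds give $\ell(x,v_j)\le\ell_0(x,y)+j$. The number of rounds needed for the whole path is therefore at most
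\[
\sum_{j=1}^p2^{i_j}\le p+\frac{2n/K}{\sigma_0}\le4L.\qedhere
\]
\end{proof}

Paths of larger volume need fewer sources, because a random set is more likely to pass near them.

\begin{lemma}\label{L-mssp}
Let $S$ be a set of $\Ot(\sqrt n)$ vertices. Whp, in $\Ot(mL+n^{2+\eps}/L)$ time one can compute values $\hat d(s,v)$ with $d(s,v)\le\hat d(s,v)\le d(s,v)+4$ for all $s\in S$ and $v\in V$.
\end{lemma}
\begin{proof}
First apply Lemma~\ref{L-search} with $K=\sqrt n$ and $X=S$. The initial labels are $\ell_0(s,s)=0$, and $\infty$ elsewhere. Call the resulting labels $\ell_S$.

Next, for each scale $K$, form a set $H_K$ by taking every vertex independently with probability $cK\log n/n$, where $c$ is a large constant. Whp $H_K$ is nonempty and has $\Ot(K)$ vertices. We compute valid labels $\ell_K$ for the sources $H_K$ as follows.
\begin{itemize}
\item For $K=L$, we run BFS from every vertex of $H_L$, so that the labels are exact. This takes $\Ot(mL)$ time.
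\item For $K>L$, one BFS from the set $H_K$ finds for each vertex $y$ a nearest vertex $p_K(y)\in H_K$. We set $\ell_0(p_K(y),y)=d(y,H_K)$, set all other labels to $\infty$, and apply Lemma~\ref{L-search}.
\end{itemize}
Replace all labels above $2L+2$ by $\infty$, and let
\begin{equation}\label{E-combine}
\hat d(s,v)=\min\Big\{\ell_S(s,v),\ \min_K\min_{h\in H_K}\big(\ell_K(h,s)+\ell_K(h,v)\big)\Big\}.
\end{equation}
The second term is a $(\min,+)$ product with dimensions $\Ot(\sqrt n),\Ot(\sqrt n),n$, whose finite entries are nonnegative integers of size $O(L)$. Such a product costs $\Ot(L)$ times as much as an ordinary one~\cite{AGM}. By~\eqref{E-mm} this is $\Ot(Ln^{1.63})$, which is $\Ot(n^2/L)$ because $L^2\le n^{0.32}$. This proves the time bound.

All labels are valid, so $\hat d\ge d$. For the upper bound, fix in advance a shortest path $\pi$ for each pair $(s,v)$, and let $U_\pi=\bigcup_{y\in\pi}B(y)$. If $B(y)$ and $B(y')$ intersect, then $d(y,y')\le4$. As $\pi$ is a shortest path, each vertex therefore lies in at most five of the sets in this union. Hence
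\[
|U_\pi|\ge\vol(\pi)/20.
\]
By a union bound over all pairs and scales, whp $H_K$ meets $U_\pi$ whenever $|U_\pi|\ge n/(40K)$.

If $\vol(\pi)\le\sqrt n$, then $\ell_S(s,v)=d(s,v)$. Otherwise let $K$ be the smallest scale with $\vol(\pi)>n/(2K)$. Then $H_K$ meets $U_\pi$, so some vertex $y$ of $\pi$ has $d(y,H_K)\le2$. We claim that some $h\in H_K$ satisfies
\[
\ell_K(h,s)\le2+d(y,s)\qquad\text{and}\qquad\ell_K(h,v)\le2+d(y,v).
\]
If $K=L$, the labels are exact and any nearest $h$ will do. If $K>L$, then $\vol(\pi)\le n/K$ by the minimality of $K$. We take $h=p_K(y)$ and apply Lemma~\ref{L-search} to the two subpaths of $\pi$ that start at $y$. This proves the claim. Both labels are at most $2L+2$, and their sum is at most $d(s,v)+4$.
\end{proof}

\subsection{Graphs of large diameter}

When the diameter is large, a random sample contains a vertex whose eccentricity is well above $2D/3$, as observed in~\cite{RV}. This leaves enough room to search in a sparse subgraph. We use the following result of Thorup and Zwick~\cite{TZ06}. For each fixed integer $k\ge2$, one can compute in $O(mn^{1/k})$ expected time a subgraph with $O(n^{1+1/k})$ edges in which every distance $d$ grows to at most $d+O(d^{1-1/(k-1)})$. By restarting long runs, the time bound holds whp up to a logarithmic factor.

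\begin{lemma}\label{L-large}
There is a constant $L_0=L_0(\eps)$ such that if $D>L\ge L_0$, then whp one can find a vertex of eccentricity at least $2D/3$ in $\Ot(mn^\eps+n^{2+\eps}/L)$ time.
\end{lemma}
\begin{proof}
Build the subgraph $G'$ above with $k=\lceil1/\eps\rceil+1$. For $L_0$ large enough, every distance in $G'$ exceeds the distance in $G$ by at most $D/6$. Sample each vertex with probability $\min\{1,c\log n/L\}$, and run BFS in $G'$ from every sampled vertex. Return the sampled vertex $x$ of largest eccentricity in $G'$.

More than $L/6$ vertices of a diameter path are within distance $D/6$ of its first vertex, and each of them has eccentricity at least $5D/6$. Whp one of them is sampled. Then $\ecc(x)\ge5D/6-D/6$.
\end{proof}

We can now prove our main theorem.

\begin{reminder}{Theorem~\ref{T-undirected}}
For every constant $\eps>0$ there is a randomized algorithm for connected undirected unweighted graphs that, with high probability, runs in $O(n^{1+\eps}\sqrt m+n^{1.84+\eps})$ time and returns $\hat D$ with $(2D-1)/3-4\le\hat D\le D$.
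\end{reminder}
\begin{proof}
Take $L_0$ to be a power of two. Let $L$ be the largest power of two not exceeding $\min\{n/\sqrt m,\,n^{0.16}\}$, or $L_0$ if that is larger. Then $mL=O(n\sqrt m)$ and $n^2/L=O(n\sqrt m+n^{1.84})$.

Compute the eccentricity $e$ of an arbitrary vertex, so that $e\le D\le2e$. If $e>L$, let $x$ be the vertex given by Lemma~\ref{L-large}. Otherwise $D\le2L$. In this case we apply Lemma~\ref{L-mssp} to the set $S$ of Lemma~\ref{L-RV}, and let $x\in S$ maximize $\max_v\hat d(x,v)$. Whp
\[
\ecc(x)\ge\max_v\hat d(x,v)-4\ge\max_{s\in S}\ecc(s)-4\ge(2D-1)/3-4.
\]
In both cases we compute $\hat D=\ecc(x)$ by one more BFS, so $\hat D\le D$. Running the algorithm with $\eps/2$ in place of $\eps$ absorbs the logarithmic factors.
\end{proof}

\section{Improving the running time for directed graphs}\label{s-directed}

In this section $G$ is directed and has nonnegative edge weights $w$. An undirected edge is treated as two opposite edges. For a set $S\subseteq V$, define the radii $r^\OUT(v)=d(v,S)$ and $r^\IN(v)=d(S,v)$, and the balls
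\[
B^\OUT(v)=\{x:d(v,x)<r^\OUT(v)\},\qquad B^\IN(v)=\{x:d(x,v)<r^\IN(v)\}.
\]
The following construction is due to Thorup and Zwick~\cite{TZ01} and was derandomized in~\cite{KRQV}. We include a proof of the time bound that we need.

\begin{lemma}\label{L-balls}
For any integer $1\le s\le n$, one can compute deterministically in $\Ot(m+ns^2)$ time a set $S$ of size $\Ot(n/s)$, together with all radii, all balls, and the distances that define the balls. Every ball has at most $s$ vertices, and every vertex lies in at most $2s$ of the balls $B^\IN(v)$.
\end{lemma}
\begin{proof}
For each $v$ and each direction, list $s$ closest vertices in order of distance. Dijkstra's algorithm, stopped after $s$ vertices, needs only the $s$ lightest edges at each vertex. So all lists take $\Ot(m+ns^2)$ time.

Given $O(n)$ sets of size $t$ in a universe $Y$, the greedy algorithm finds a hitting set of size $O(|Y|t^{-1}\log n)$ in $\Ot(nt)$ time. We start with a set $S$ that hits all the lists. From now on every ball is a prefix of its list, and every radius can be read from the list. Adding vertices to $S$ only shrinks the balls.

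Let $Y=V$, and repeat the following while $|Y|>n/s$. Put $t=\lceil|Y|s/n\rceil$. From each in-ball with at least $t$ vertices of $Y$, take the first $t$ of them. Add to $S$ a hitting set for these sets, which has size $O((n/s)\log n)$. Every in-ball now has at most $t-1<|Y|s/n$ vertices of $Y$. Hence fewer than half of the vertices of $Y$ lie in more than $2s$ in-balls, and we keep only those in $Y$.

After $O(\log n)$ iterations we add what remains of $Y$ to $S$. This completes the construction, since a vertex of $S$ lies in no ball.
\end{proof}

Call a pair $(a,b)$ \emph{proper} if $r^\OUT(a)>0$ and $r^\IN(b)>0$. For such a pair let $r(a,b)=r^\OUT(a)+r^\IN(b)$, and define
\begin{align*}
\lambda_1(a,b)&=\min\Big\{r(a,b)-W,\ \min_{x\in B^\OUT(a)\cap B^\IN(b)}\big(d(a,x)+d(x,b)\big)\Big\},\\
\lambda_2(a,b)&=\min\Big\{r(a,b),\ \min_{x\in B^\OUT(a),\,y\in B^\IN(b)}\big(d(a,x)+w(x,y)+d(y,b)\big)\Big\}.
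\end{align*}
Here $W$ bounds the edge weights, $w(x,x)=0$, and $w(x,y)=\infty$ for the other nonedges. For $i\in\{1,2\}$, Algorithm~$i$ runs Dijkstra's algorithm to and from every vertex of $S$, and computes $\lambda_i$ for all proper pairs. It returns the largest value $\hat D_i$ among the distances found and the values of $\lambda_i$.

\begin{lemma}\label{L-quality}
We have $(2D-W)/3\le\hat D_1\le D$ and $2D/3\le\hat D_2\le D$.
\end{lemma}
\begin{proof}
We first show that for every proper pair,
\begin{equation}\label{E-lambda}
\lambda_1(a,b)=\min\{r(a,b)-W,\ d(a,b)\},\qquad\lambda_2(a,b)=\min\{r(a,b),\ d(a,b)\}.
\end{equation}
Both inner minima in the definitions are at least $d(a,b)$. Let $x$ be the last vertex of a shortest path from $a$ to $b$ that lies in $B^\OUT(a)$. If $x=b$, both inner minima equal $d(a,b)$. Otherwise let $y$ be the next vertex, so that $d(a,y)\ge r^\OUT(a)$ and $d(a,x)\ge r^\OUT(a)-W$. If $d(a,b)<r(a,b)-W$, then $x\in B^\IN(b)$. If $d(a,b)<r(a,b)$, then $y\in B^\IN(b)$. This proves~\eqref{E-lambda}, and hence $\hat D_i\le D$.

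Now let $d(a,b)=D$ and $r=\min\{r^\OUT(a),r^\IN(b)\}$. By the triangle inequality, the searches to and from $S$ find a distance of at least $D-r$. If $r=0$ we are done. Otherwise $(a,b)$ is proper, so $\hat D_1\ge\min\{2r-W,D\}$. The first bound follows from
\[
\max\{D-r,\ 2r-W\}\ge\frac{2(D-r)+(2r-W)}3=\frac{2D-W}3.
\]
The same calculation without $W$ gives the second.
\end{proof}

\begin{reminder}{Theorem~\ref{T-directed}}
Let $G$ be a directed or undirected graph with $m\ge n^{3/2}$ edges and weights in $[0,W]$. An estimate with $(2D-W)/3\le\hat D\le D$ can be computed deterministically in $\Ot(nm^{2/3})$ time.
\end{reminder}
\begin{proof}
We use Algorithm~1. To compute $\lambda_1$, we go over each $a$, each $x\in B^\OUT(a)$, and each of the at most $2s$ vertices $b$ with $x\in B^\IN(b)$. The total time is $\Ot(mn/s+ns^2+n^2)$. Take $s=\lceil m^{1/3}\rceil$, and note that $n^2\le nm^{2/3}$.
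\end{proof}

\begin{reminder}{Theorem~\ref{T-true}}
Let $G$ be a directed or undirected graph with nonnegative weights. An estimate with $2D/3\le\hat D\le D$ can be computed deterministically in $\Ot(n^{3/2}\sqrt m)$ time.
\end{reminder}
\begin{proof}
We use Algorithm~2. For a fixed $a$, we tabulate $\min_{x\in B^\OUT(a)}(d(a,x)+w(x,y))$ for all $y\in V$ in $O(sn)$ time. Each value $\lambda_2(a,b)$ then takes $O(s)$ time. The total time is $\Ot(mn/s+n^2s)$, and we take $s=\lceil\sqrt{m/n}\,\rceil$.
\end{proof}

\section{Appendix}

The algorithm of Theorem~\ref{T-undirected} consists of the following steps.
\begin{enumerate}
\item Choose $L\approx\min\{n/\sqrt m,\,n^{0.16}\}$, and compute the eccentricity $e$ of one vertex.
\item If $e>L$, find the vertex $x$ of Lemma~\ref{L-large} and return $\ecc(x)$.
\item Compute the values $b(v)$ and the set $S$ of Lemma~\ref{L-RV}.
\item Compute $\ell_S$ by Lemma~\ref{L-search} at scale $\sqrt n$.
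\item For $K=L,2L,\dots,\sqrt n$, sample $H_K$ and compute $\ell_K$. Use BFS if $K=L$, and Lemma~\ref{L-search} otherwise.
\item Compute $\hat d$ by~\eqref{E-combine}, choose $x\in S$ maximizing $\max_v\hat d(x,v)$, and return $\ecc(x)$.
\end{enumerate}

\end{document}
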